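\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\gm}{\mathfrak{g}^{\mathfrak{m}}}
\newcommand{\dg}{\mathfrak{dg}}
\newcommand{\ls}{\mathfrak{ls}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\s}{\mathsf{s}}
\DeclareMathOperator{\ad}{ad}

\title{Motivic Exceptional Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cusp forms enter the depth filtration on multiple zeta values in two ways. They give quadratic relations in the depth-graded motivic Lie algebra, and they give Brown's exceptional solutions of the linearised double shuffle equations. We connect the two by letting a Grossman--Larson group act on ordered products over a lattice. This proves Brown's conjecture that the exceptional elements are motivic, with lifts that are sparse in every depth. We also show that these elements and the generator of weight three generate a free Lie algebra. This gives the lower bound predicted by Broadhurst and Kreimer in weight $3r$ and depth $r$, for all $r$.
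\end{abstract}

\section{Introduction}

A multiple zeta value
\[
\zeta(k_1,\dots,k_r)=\sum_{0<n_1<\dots<n_r}n_1^{-k_1}\cdots n_r^{-k_r}
\]
has weight $k_1+\dots+k_r$ and depth $r$. The motivic versions of these numbers are governed by a Lie algebra $\gm$, which is free on generators $\sigma_3,\sigma_5,\dots$ \cite{Br12}. Its associated graded $\dg$ for the depth is not free. The motivic Broadhurst--Kreimer conjecture \cite{BK,Br21} predicts that the enveloping algebra of $\dg$ has the Hilbert series
\begin{equation}\label{eq:BK}
\frac{1}{1-\mathbb{O}t+\mathbb{S}t^2-\mathbb{S}t^4},\qquad \mathbb{O}=\frac{s^3}{1-s^2},\qquad \mathbb{S}=\frac{s^{12}}{(1-s^4)(1-s^6)},
\end{equation}
where $s$ counts weight and $t$ counts depth. The series $\mathbb{S}$ counts cusp forms for $SL_2(\mathbb{Z})$, and it occurs twice. Its first occurrence is explained by the Ihara--Takao relations, one for each even period polynomial $p$. To explain the second, Brown \cite{Br21} attached to $p$ an explicit \emph{exceptional element} $\ee_p$ of depth four in the linearised double shuffle Lie algebra $\ls\supseteq\dg$. He conjectured that $\ee_p$ is motivic, meaning that it lies in $\dg$. Our goal is to prove this by joining the two constructions.
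\[
\begin{tikzcd}
\text{Even period polynomials}\arrow{r}\arrow{d}&\text{Exceptional elements in }\ls\arrow[dotted]{d}\\
\text{Ihara--Takao relations, lifted to }\gm\arrow[dotted]{r}&\text{Exceptional elements in }\dg
\end{tikzcd}
\]

Brown checked the conjecture in low weights. There the lifted relations are multiples of $\ee_p$, modulo fourfold brackets and higher depth, with factors such as $691/144$. He later gave a second family of elements of depth four, which is motivic by construction \cite{Br17}, see also \cite{MT}. We know of no proof in the literature that relates the two families in general weight. The recent solution of the Deligne--Drinfeld conjecture, see \cite{Wil}, characterises $\gm$ by the associator equations, but does not by itself lift $\ee_p$ to a solution of them.

For each Hecke eigenform $f$ of weight $K$, with even period polynomial $p$, we construct a lift $\xi_f$ of the Ihara--Takao relation such that
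\[
\xi_f=-\frac{\pi^2}{2}\,\frac{L(f,K-3)}{L(f,K-1)}\,\ee_p+(\text{depth}\geq5).
\]
Both $L$-values are convergent Euler products, so the conjecture follows in all weights (Theorem \ref{thm:main}). Brown observed that $\ee_p$ is sparse, and we show that $\xi_f$ is sparse in every depth. We then prove that the $\ee_p$ and the class of $\sigma_3$ generate a free Lie algebra (Theorem \ref{thm:free}). This gives the lower bound predicted by \eqref{eq:BK} in weight $3r$ and depth $r$, for every $r$. The full equality \eqref{eq:BK} is not proved here. To our recollection, a link between Brown's factors and critical $L$-values was proposed by S.~Yasuda in unpublished notes. We have not seen these notes, and we claim no priority for the shape of the formula.

The method formally resembles the scheme of Rahm's planar regularity structures \cite{Rahm}, which builds on \cite{BrKa,BrMa}. There, a grafting product on a free Lie algebra is deformed by Taylor expanding the decorations, and the post-Lie Guin--Oudom construction turns it into a Grossman--Larson product. Renormalisation is then required to respect the products in Chen's identity. We work with the Ihara bracket, whose post-Lie description is given in \cite{BuK}. An ordered product over a lattice is loosely analogous to the rough path. Reversing all rows of the lattice in one direction is a renormalisation by a Grossman--Larson group element, and this element is motivic. A full turn of the direction restores the product, which forces a relation.

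The coefficients of our lattice products are the multiple $\wp$-functions of \cite{KK}, which are relatives of multiple Eisenstein series \cite{GKZ}. The Ihara group law was found in the Fourier expansion of these series in \cite{BT}. Changes of the lattice order are used in \cite{Yu}, following Bachmann, and products over rays are familiar from wall-crossing \cite{KS}. A Lie algebra with generators of weights $2,3,5,7,\dots$ and cuspidal relations, like the one below, is predicted in \cite{BKM}.

Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:lattice} proves the identity for a full turn. In Section \ref{sec:main} we extract one relation for each eigenform, compute its leading term, and prove freeness.

\section{Preliminaries}\label{sec:prelim}

We recall the post-Lie algebra behind the Ihara bracket, the motivic Lie algebra, and Brown's construction. Scalars are extended from $\mathbb{Q}$ to $\mathbb{C}$ when needed.

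\subsection{The Ihara bracket and deformed grafting}

Let $\mathfrak{L}\subset\mathbb{Q}\langle e_0,e_1\rangle$ be the free Lie algebra on $e_0,e_1$. The weight of a word is its length, and its depth is the number of letters $e_1$. For $F\in\mathfrak{L}$, let $\partial_F$ be the derivation with
\[
\partial_Fe_0=[e_0,F],\qquad\partial_Fe_1=0.
\]
The product $F\triangleright F'=\partial_FF'$ makes $\mathfrak{L}$ a post-Lie algebra. Its second bracket is the Ihara bracket
\[
\{F,F'\}=F\triangleright F'-F'\triangleright F+[F,F'],\qquad[\partial_F,\partial_{F'}]=\partial_{\{F,F'\}}.
\]
The Guin--Oudom construction \cite{ELM} extends $\triangleright$ to the enveloping algebra. A group-like series $G$ then acts by the algebra automorphism
\[
G\triangleright e_0=G^{-1}e_0G,\qquad G\triangleright e_1=e_1,
\]
and the Grossman--Larson product is $G\ast G'=G\,(G\triangleright G')$, see \cite{BuK}. This is an action of the group for $\ast$, and $\exp_\ast(F)$ acts as $\exp(\partial_F)$.

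The elements $b_k=e_0^{k-1}e_1$, $k\geq1$, freely generate a subalgebra. The maps above preserve this subalgebra and its ideal $(b_1)$. They therefore act on
\[
\B=\mathbb{Q}\langle b_1,b_2,\dots\rangle/(b_1)=\mathbb{Q}\langle b_2,b_3,\dots\rangle .
\]
We write elements of depth $r$ as commutative polynomials:
\[
e_0^{j_0}e_1e_0^{j_1}\cdots e_1e_0^{j_r}\leftrightarrow y_0^{j_0}\cdots y_r^{j_r},\qquad
b_{j_1+1}\cdots b_{j_r+1}\leftrightarrow x_1^{j_1}\cdots x_r^{j_r}.
\]
A monomial that misses one of $x_1,\dots,x_r$ is zero in $\B$. For $F$ of depth $r$, the identity $\partial_Fb_{j+1}=[e_0^j,F]e_1$ reads
\begin{equation}\label{eq:action}
\partial_Fb_{j+1}=(x_1^j-x_{r+1}^j)\,F(x_1,\dots,x_{r+1}).
\end{equation}

\begin{example}
For odd $a\geq3$, let $\bar\sigma_a=\ad(e_0)^{a-1}e_1=(y_0-y_1)^{a-1}$ and $D_a=\partial_{\bar\sigma_a}$. Then
\begin{equation}\label{eq:graft}
D_ab_k=\sum_{\ell}(-1)^\ell\binom{a-1}{\ell}[b_{k+\ell},b_{a-\ell}].
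\end{equation}
This is a deformed grafting: the letter $b_a$ is attached to $b_k$, and $\ell$ units of decoration move between them with a binomial weight.
\end{example}

\subsection{The motivic Lie algebra}

The motivic Lie algebra $\gm$ is a weight-graded subalgebra of $(\mathfrak{L},\{\cdot,\cdot\})$, concentrated in weights at least three. The lowest depth parts of its elements span the bigraded subalgebra $\dg$. The enveloping algebra of $\dg$ is dual to the algebra of depth-graded motivic multiple zeta values modulo $\zeta^{\mathfrak m}(2)$ \cite{Br21}.

Let $\Phi$ be the Drinfeld associator. It is the group-like series without terms of weight one in which $e_1e_0^{k_1-1}\cdots e_1e_0^{k_r-1}$ has the coefficient $\zeta(k_1,\dots,k_r)$, for $k_r\geq2$. Put $\Phi_\rho=\Phi(e_0/\rho,e_1/\rho)$ for $\rho\in\mathbb{C}^\times$.

\begin{theorem}[{\cite[\S5]{Br14}}]
There is an element $\sigma$ in the completion of $\gm\otimes\mathbb{R}$ such that $\Phi=\exp_\ast(\sigma)\ast\Phi_{-1}$.
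\end{theorem}

The series $\exp_\ast(\sigma)$ is Deligne's single-valued associator. Changing the signs of $e_0,e_1$ exchanges $\Phi$ and $\Phi_{-1}$, so it sends $\sigma$ to $-\sigma$. Hence $\sigma$ has only odd weights. By comparing terms of depth one, we get
\[
\sigma=\sum_{k\geq3\text{ odd}}2\zeta(k)\sigma_k,\qquad\sigma_k=\bar\sigma_k+(\text{depth}\geq2)\in\gm\otimes\mathbb{R}.
\]
We use these elements $\sigma_k$ from now on. Rescaling gives
\begin{equation}\label{eq:sv}
\Phi_\rho\triangleright b=\exp(S_\rho)(\Phi_{-\rho}\triangleright b),\qquad S_\rho=\sum_{k\geq3\text{ odd}}2\zeta(k)\rho^{-k}\partial_{\sigma_k}.
\end{equation}

The space $\ls\subset\mathfrak{L}$ is defined by the linearised double shuffle equations. We need only the following properties.

\begin{proposition}[\cite{Br21}]\label{prop:ls}
We have $\dg\subseteq\ls$. An element $F\in\ls$ of weight $K$ and depth $r$ vanishes unless $K-r$ is even. It is invariant under cyclic permutation of $y_0,\dots,y_r$. If $r=4$, then
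\begin{multline}\label{eq:stuffle}
F(y_0,z,y_1,y_2,y_3)+F(y_0,y_1,z,y_2,y_3)\\+F(y_0,y_1,y_2,z,y_3)+F(y_0,y_1,y_2,y_3,z)=0.
\end{multline}
\end{proposition}

\subsection{Period polynomials and exceptional elements}

Unless we say otherwise, $a$ and $b$ denote odd integers that are at least three. For even $K$, let $P_K$ be the space of rational polynomials $p=\sum_{a+b=K}p_{a,b}x^{a-1}y^{b-1}$ such that
\begin{equation}\label{eq:period}
p(u,v)=-p(v,u),\qquad p(u,v)=p(u,u+v)-p(v,u+v).
\end{equation}
For a cusp form $f$ of weight $K$, put $\omega_m=(m-1)!\,(2\pi)^{-m}L(f,m)$, and let $p_f$ have the coefficients
\begin{equation}\label{eq:pf}
p_{a,b}=\frac{(-1)^{(a-1)/2}\,\omega_a}{(a-1)!\,(b-1)!}.
\end{equation}
By the Eichler--Shimura--Manin theorem \cite{KZ}, the map $f\mapsto p_f$ is an isomorphism from the cusp forms of weight $K$ onto $P_K\otimes\mathbb{C}$. The Ihara--Takao relations, see \cite{Sch,Br21}, state that
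\begin{equation}\label{eq:IT}
\sum_{a<b}p_{a,b}\{\bar\sigma_a,\bar\sigma_b\}=0\qquad\text{for }p\in P_K.
\end{equation}

\begin{definition}[\cite{Br21}]
For $p\in P_K$, let $p_1=p/(xy)$ and $p_0=p/(xy(x-y))$. The exceptional element of $p$ is
\[
\ee_p=\sum_{\mathbb{Z}/5\mathbb{Z}}\Big(p_1(y_4-y_3,y_2-y_1)+(y_0-y_1)\,p_0(y_2-y_3,y_4-y_3)\Big),
\]
summed over the cyclic permutations of $y_0,\dots,y_4$. A polynomial in $y_0,\dots,y_r$ is called sparse if each of its monomials misses at least one variable.
\end{definition}

\begin{theorem}[\cite{Br21}]
For every $p\in P_K$, the element $\ee_p$ is sparse and lies in $\ls$.
\end{theorem}

\section{Reordering a lattice as a renormalisation}\label{sec:lattice}

In this section we form ordered products over a lattice and follow them as the order turns. We work in the quotient of $\B\otimes\mathbb{C}$ by all weights above an arbitrary fixed bound. This algebra is finite-dimensional, its augmentation ideal is nilpotent, and we give it a submultiplicative norm. Ordered products increase from left to right. Put
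\[
T(z)=1+\sum_{k\geq2}b_kz^{-k},\qquad C_\rho(z)=\prod_{n\in\mathbb{Z}}T(z+n\rho).
\]
We begin with a single row. The next lemma is Bouillot's reduction of multitangent functions \cite{Bou}, written with the Grossman--Larson action; compare \cite{BT}.

\begin{lemma}\label{lem:row}
We have
\[
C_\rho(z)=1+\sum_{k\geq2}(\Phi_\rho\triangleright b_k)\sum_{n\in\mathbb{Z}}(z+n\rho)^{-k}.
\]
In particular, $C_\rho(z)=\exp(S_\rho)\,C_{-\rho}(z)$.
\end{lemma}

\begin{proof}
Dividing $e_0,e_1$ by $\rho$ turns $T(z)$ into $T(\rho z)$, so we may take $\rho=1$. For $k_1,\dots,k_r\geq2$, let
\[
Z_{k_1,\dots,k_r}(t)=\sum_{j\geq0}\langle\Phi,e_0^je_1e_0^{k_1-1}\cdots e_1e_0^{k_r-1}\rangle\,t^j .
\]
The series $\Phi$ is orthogonal to the shuffle product of $e_0$ with any word. This says that $Z'_{k_1,\dots,k_r}=-\sum_ik_iZ_{k_1,\dots,k_i+1,\dots,k_r}$. The sums $\sum_{0<n_1<\dots<n_r}\prod_i(t+n_i)^{-k_i}$ satisfy the same equations and have the same values at $t=0$. So they have these Taylor series.

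Write $\Phi e_1=\sum_je_0^je_1V_j$ and $\Phi^{-1}=\sum_iU_ie_0^i$, where $U_i,V_j$ are series in the letters $b_k$. The inverse of $\Phi$ is obtained by reversing each word and multiplying it by $(-1)^{\text{weight}}$. Modulo $b_1$, we therefore have
\[
\sum_iU_it^i=\cdots T(t-2)T(t-1),\qquad\sum_jV_jt^j=T(t+1)T(t+2)\cdots.
\]
Hence, for each $k\geq1$,
\[
\Phi\triangleright b_k=\Phi^{-1}e_0^{k-1}\Phi e_1=\sum_{i,j}U_i\,b_{k+i+j}V_j
\]
is the coefficient of $t^{-k}$ in $C_1(t)$. It vanishes for $k=1$. The two sides of the first claim are thus periodic functions with the same polar parts. Both tend to $1$ as $|\operatorname{Im}z|\to\infty$, so they agree. The second claim follows from \eqref{eq:sv}.
\end{proof}

Now fix a lattice $\Lambda\subset\mathbb{C}$ of covolume $A$, and a point $t\notin\Lambda$. The letter $b_2$ prevents absolute convergence over $t+\Lambda$, so we use a cut-off. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $N\geq1$, put
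\[
u_N(z)=\chi(|z|/N)\,(T(z)-1),\qquad E_N(\theta;t)=\prod_{z\in t+\Lambda}(1+u_N(z)).
\]
Here the points are ordered by $\operatorname{Im}(e^{-\ii\theta}z)$, and $\theta$ is not the argument of a lattice vector. The product is finite, so $E_N$ is a $2\pi$-periodic step function of $\theta$.

Let $\rho\in\Lambda$ be primitive and put $R=|\rho|$. A \emph{row} is a coset $\ell$ of $\mathbb{Z}\rho$ in $t+\Lambda$. Its height is $h_\ell=R\operatorname{Im}(z/\rho)$, for any $z\in\ell$. The heights form an arithmetic progression with step $A/R$. Let $C_\ell^\pm$ be the product of the factors $1+u_N(z)$ along $\ell$ in the direction $\pm\rho$. With the rows ordered by height, the one-sided limits of $E_N$ at $\arg\rho$ are
\[
E_N^\pm(\rho;t):=E_N(\arg\rho\mp0;t)=\prod_\ell C_\ell^\pm .
\]

We will need the function
\[
\gamma(h)=\int_{\mathbb{R}}\frac{\chi(|x+\ii h|)}{(x+\ii h)^2}\,dx=\int_{\mathbb{R}}\frac{\chi(|x+\ii h|)-1}{(x+\ii h)^2}\,dx,\qquad h\neq0 .
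\]
It is even and supported in $[-2,2]$, and the second expression extends it continuously to $h=0$. In polar coordinates,
\[
\int_\epsilon^\infty\gamma(h)\,dh=\int_0^\pi e^{-2\ii\phi}\int_{\epsilon/\sin\phi}^\infty\chi(r)\,\frac{dr}{r}\,d\phi .
\]
For $\sin\phi\geq\epsilon$, the inner integral is $\log\sin\phi$ plus a term independent of $\phi$. Letting $\epsilon\to0$ gives
\begin{equation}\label{eq:gamma}
\int_0^\infty\gamma(h)\,dh=\int_0^\pi e^{-2\ii\phi}\log\sin\phi\,d\phi=-\frac{\pi}{2}.
\end{equation}

\begin{lemma}\label{lem:jump}
Let $\lambda=\log(2+R)$. There is a constant $\kappa$ such that, uniformly in $N$ and $\rho$,
\[
E_N^\pm(\rho;t)=O(\lambda^\kappa),\qquad E_N^+(\rho;t)-E_N^-(\rho;t)=O(\lambda^\kappa R^{-3}).
\]
\end{lemma}

\begin{proof}
Both $R$ and the moduli of the points of $t+\Lambda$ are bounded away from zero. Write $u_N=g\,b_2+v$, where $g(z)=\chi(|z|/N)z^{-2}$. The function $g$ is even and $|g|\leq|z|^{-2}$. Furthermore, $\nabla g$ and $v$ are $O(|z|^{-3})$, uniformly in $N$.

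Let $z_\ell$ be a point of least modulus in $\ell$. Then $|\operatorname{Re}(z_\ell/\rho)|\leq1/2$ and $|z_\ell+n\rho|\geq\max(|z_\ell|,|n|R/2)$. Hence
\begin{equation}\label{eq:rest}
\sum_{z\in\ell,\,z\neq z_\ell}|z|^{-k}=O\big(R^{-1}(R+|z_\ell|)^{1-k}\big),\qquad k=2,3.
\end{equation}
Put $m(r)=\min(r^2,rR)$, $\alpha_\ell=\sum_{z\in\ell}|z|^{-2}$ and $\eta_\ell=R^{-1}(R+|z_\ell|)^{-2}$. By \eqref{eq:rest}, we have $\alpha_\ell=O(1/m(|z_\ell|))$. Counting points and counting heights shows that $O(m(r))$ rows have $|z_\ell|\leq r$. Summing over dyadic ranges of $|z_\ell|$, we get
\begin{equation}\label{eq:dyadic}
\begin{gathered}
\sum_\ell\alpha_\ell^2=O(1),\qquad\sum_{|z_\ell|\leq R}\alpha_\ell=O(\lambda),\\
\sum_\ell|z_\ell|^{-2}=O(\lambda),\qquad\sum_\ell\alpha_\ell\eta_\ell=O(\lambda R^{-3}).
\end{gathered}
\end{equation}

We first bound products of rows. With $g_\ell=\sum_{z\in\ell}g(z)$, we have
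\begin{equation}\label{eq:rowexp}
C_\ell^\pm=1+g_\ell b_2+O\Big(\alpha_\ell^2+\sum_{z\in\ell}|z|^{-3}\Big).
\end{equation}
If $|z_\ell|>R$, then $|h_\ell|\geq|z_\ell|/2$. We compare $g_\ell$ with the integral of $g$ along the row. The error is at most the total variation of $g$ on that line, so
\begin{equation}\label{eq:riemann}
g_\ell=\frac{\bar\rho}{\rho}\,\frac{\gamma(h_\ell/N)}{RN}+O(h_\ell^{-2}).
\end{equation}
Only $O(RN)$ rows have $\gamma(h_\ell/N)\neq0$. Together with \eqref{eq:dyadic}, this gives $\sum_\ell\|C_\ell^\pm-1\|=O(\lambda)$. By nilpotency, every product of factors $C_\ell^\pm$ from distinct rows is bounded by a constant times a fixed power of $\lambda$.

By telescoping, it remains to show that $\sum_\ell\|C_\ell^+-C_\ell^-\|=O(\lambda R^{-3})$. Expand both products. The terms with at most one factor $u_N$ cancel. A term with at least three factors involves two points other than $z_\ell$, so these terms contribute $O(\alpha_\ell\eta_\ell)$ by \eqref{eq:rest}. The terms with two factors give the sum, over $z$ before $z'$ in the direction $\rho$, of
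\[
[u_N(z),u_N(z')]=g(z)[b_2,v(z')]+g(z')[v(z),b_2]+[v(z),v(z')].
\]
The summands in which $v$ is evaluated at a point other than $z_\ell$ again contribute $O(\alpha_\ell\eta_\ell)$. As $g$ is even, what is left equals
\[
[v(z_\ell),b_2]\sum_{n\geq1}\big(g(n\rho+z_\ell)-g(n\rho-z_\ell)\big).
\]
The segment between $n\rho-z_\ell$ and $n\rho+z_\ell$ has distance at least $nR/2$ from the origin. So this expression is $O(|z_\ell|^{-2}R^{-3})$, and \eqref{eq:dyadic} finishes the proof.
\end{proof}

Next we remove the cut-off. This leaves a finite counterterm, which depends on the direction. Put
\[
P^\pm(\rho;t)=\prod_\ell C_{\pm\rho}(z_\ell),\qquad c_\rho=-\frac{\pi\bar\rho}{2A\rho}.
\]
By Lemma \ref{lem:row}, the factors tend to $1$ exponentially in $|h_\ell|$. So the products converge, they are meromorphic in $t$, and $P^+=\exp(S_\rho)P^-$.

\begin{lemma}\label{lem:limit}
For fixed $\rho$, we have $\lim_{N\to\infty}E_N^\pm(\rho;t)=e^{c_\rho b_2}P^\pm(\rho;t)\,e^{c_\rho b_2}$.
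\end{lemma}

\begin{proof}
Implied constants may now depend on $\rho$. Let $H$ be large. For $|h_\ell|>H$, equation \eqref{eq:rowexp} gives $C_\ell^\pm=\exp(g_\ell b_2)+O(h_\ell^{-2})$. The sum $\sum_\ell|g_\ell|$ is bounded uniformly in $N$. Hence
\[
\prod_{h_\ell>H}C_\ell^\pm=\exp\Big(b_2\sum_{h_\ell>H}g_\ell\Big)+O(1/H).
\]
By \eqref{eq:riemann}, the sum in the exponent is a Riemann sum with mesh $A/(RN)$, up to $O(1/H)$. By \eqref{eq:gamma}, this Riemann sum tends to $c_\rho$. The same holds for the rows with $h_\ell<-H$, since $\gamma$ is even. Each of the finitely many other rows converges to $C_{\pm\rho}(z_\ell)$. Let $N\to\infty$ and then $H\to\infty$.
\end{proof}

Let $\delta=\ad(b_2)$, which is an inner derivation of $\B$.

\begin{theorem}\label{thm:turn}
Order the primitive vectors of $\Lambda$ by argument, starting from any one of them. For $\varepsilon=1$ and for $\varepsilon=-1$, we have
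\[
\prod_\rho e^{\varepsilon c_\rho\delta}\exp(S_\rho)\,e^{-\varepsilon c_\rho\delta}=\mathrm{id}.
\]
\end{theorem}

\begin{proof}
Call the factors $W_\rho$. They satisfy $W_\rho-\mathrm{id}=O(|\rho|^{-3})$. So their ordered products over finite sets are bounded and converge to an algebra automorphism $W$.

Let $\varepsilon=1$. Fix $t,t'\notin\Lambda$ and put $Q_N(\theta)=E_N(\theta;t)E_N(\theta;t')^{-1}$. Inversion is a polynomial map on elements with constant term $1$. By Lemma \ref{lem:jump}, the jump of $Q_N$ at $\arg\rho$ is therefore $O(|\rho|^{-5/2})$, uniformly in $N$. By Lemma \ref{lem:limit}, the values $Q_N(\arg\rho\mp0)$ converge to
\[
Q_\rho^\pm=e^{c_\rho\delta}\big(P^\pm(\rho;t)P^\pm(\rho;t')^{-1}\big),
\]
and these limits satisfy $Q_\rho^+=W_\rho Q_\rho^-$.

Take finitely many primitive vectors $\rho_1,\dots,\rho_n$ in order, where $\rho_1$ is the starting vector, and put $\rho_{n+1}=\rho_1$. Between two consecutive ones, $Q_N$ changes only by its jumps. Letting $N\to\infty$ gives
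\[
\sum_{j=1}^n\|Q^+_{\rho_{j+1}}-Q^-_{\rho_j}\|=O\Big(\sum_{\rho\notin\{\rho_1,\dots,\rho_n\}}|\rho|^{-5/2}\Big).
\]
Thus $Q^+_{\rho_1}-W_{\rho_1}\cdots W_{\rho_n}Q^+_{\rho_1}$ tends to zero as the finite set grows. So $W$ fixes $Q^+_{\rho_1}$ for every $t$, and hence it fixes all Laurent coefficients at $t=0$. For $k\geq2$, the coefficient of $t^{-k}$ is $b_k$ plus terms of depth at least two. These coefficients generate the algebra, so $W=\mathrm{id}$.

For $\varepsilon=-1$, apply the same argument to $E_N(\theta;t')^{-1}E_N(\theta;t)$.
\end{proof}

\section{Motivic exceptional elements}\label{sec:main}

We now pair Theorem \ref{thm:turn} with a cusp form. The result says that a certain motivic element acts on $\B$ by an inner derivation, and this determines its leading term.

\subsection{The cuspidal relation}

Let $\mathfrak{F}$ be the free complex Lie algebra on a letter $\sd$ of weight $2$ and letters $\s_a$ of weight $a$. Define two morphisms from $\mathfrak{F}$ to the derivations of $\B\otimes\mathbb{C}$ by
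\[
\varphi_\pm(\s_a)=\partial_{\sigma_a},\qquad\varphi_\pm(\sd)=\pm\delta .
\]
The \emph{quadratic part} of an element is its part of degree two in the letters $\s_a$. In the enveloping algebra of $\mathfrak{F}$, put
\[
\s_{a,l}=\ad(\sd)^l\s_a,\qquad\mathsf{R}_{a,b,n}=\sum_{l+m=n}\frac{(-1)^l\,\s_{a,l}\,\s_{b,m}}{l!\,m!\,(a+l-1)!\,(b+m-1)!}.
\]
The next proof is a Rankin--Selberg unfolding, of the kind found in \cite{Zag,DO}.

\begin{proposition}\label{prop:relation}
Let $f$ be a normalised cuspidal Hecke eigenform of weight $K$. There is an element $\mathsf{r}_f\in\ker\varphi_+\cap\ker\varphi_-$ of weight $K$ whose quadratic part is
\begin{equation}\label{eq:quad}
\sum_{a+b+2n=K}(-1)^{(a-1)/2}\Big(-\frac12\Big)^n\omega_{K-1-n}\,\omega_{a+n}\,\mathsf{R}_{a,b,n}.
\end{equation}
\end{proposition}

\begin{proof}
Take $\Lambda=\mathbb{Z}\tau+\mathbb{Z}$, where $\tau=x+\ii y$ and $y>0$. Order the primitive vectors starting from $1$, and put
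\[
X_\rho=e^{c_\rho\ad(\sd)}\sum_a2\zeta(a)\rho^{-a}\s_a,\qquad\Omega(\tau)=\log\prod_\rho\exp(X_\rho).
\]
This is a Lie series. By Theorem \ref{thm:turn}, its part $\Omega_K(\tau)$ of weight $K$ lies in both kernels for every $\tau$.

Since $X_{-\rho}=-X_\rho$, the series $\Omega$ has no part of degree one in the $\s_a$. Its quadratic part is
\[
\frac12\sum_{\rho<\rho'}[X_\rho,X_{\rho'}]=\sum_{0\leq\arg\rho<\arg\rho'<\pi}[X_\rho,X_{\rho'}]=\frac12\sum_{\operatorname{Im}(\rho'/\rho)>0}X_\rho X_{\rho'}.
\]
Multiplying $\Lambda$ and $\rho$ by $z\in\mathbb{C}^\times$ multiplies $c_\rho$ by $z^{-2}$. So it multiplies the part of weight $k$ in $X_\rho$ by $z^{-k}$. The quadratic part of $\Omega_K$ is therefore the Poincar\'e series $\sum\psi_K|_K\,g$, summed over $g\in\Gamma_\infty\backslash PSL_2(\mathbb{Z})$. Here $\psi_K$ is the part of weight $K$ in
\[
\psi=X_1\sum_{m>0,\ \gcd(m,m')=1}X_{m\tau+m'}.
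\]
We have $c_1=-\pi/(2y)$ and $c_{m\tau+m'}-c_1=\pi\ii m/(m\tau+m')$. The factor $\zeta(b)$ removes the coprimality condition, so
\[
\psi=\sum_{a,b}\sum_{i,j\geq0}\frac{4\zeta(a)}{i!\,j!}\Big(-\frac{\pi}{2y}\Big)^iG_{b,j}(\tau)\,\ad(\sd)^i(\s_a\s_{b,j}).
\]
Here, by the Lipschitz formula and with $\varsigma_{k}(N)=\sum_{l\mid N}l^{k}$,
\[
G_{b,j}(\tau)=\sum_{m>0,\ m'\in\mathbb{Z}}\frac{(\pi\ii m)^j}{(m\tau+m')^{b+j}}
=\frac{(-2\pi\ii)^b(2\pi^2)^j}{(b+j-1)!}\sum_{N\geq1}N^j\varsigma_{b-1}(N)e^{2\pi\ii N\tau}.
\]

The function $y^{(K+b)/2}|f(\tau)|\sum_{(m,m')\neq0}|m\tau+m'|^{-b}$ is modular invariant and bounded. For $a+b+2(i+j)=K$, it follows that
\[
y^{K-2-i}\,|G_{b,j}f|=O(y^{a/2-2}).
\]
This is integrable at $y=0$, because $a\geq3$, and the left side decays exponentially at infinity. So the Petersson product of the quadratic part of $\Omega_K$ with $f$ converges absolutely and unfolds to
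\[
I=\int_0^\infty\!\!\int_0^1\psi_K\,\bar f\,y^{K-2}\,dx\,dy .
\]
The Fourier coefficients $f_N$ of $f$ are real, and for large $\operatorname{Re}w$ they satisfy Rankin's identity
\[
\sum_{N\geq1}\frac{f_N\,\varsigma_{b-1}(N)}{N^w}=\frac{L(f,w)\,L(f,w-b+1)}{\zeta(2w-K-b+2)}.
\]
Insert a factor $y^z$ in $I$, integrate term by term for large $\operatorname{Re}z$, and continue analytically to $z=0$. The bound above justifies the continuation. With $n=i+j$, the identity is then used at $w=K-1-n$, where its denominator is $\zeta(a)$. We obtain
\begin{multline*}
I=4(4\pi)^{1-K}\sum_{a+b+2n=K}(-2\pi\ii)^b(2\pi^2)^nL(f,K-1-n)\,L(f,a+n)\\
\times\sum_{i+j=n}\frac{(-1)^i(K-2-i)!}{i!\,j!\,(b+j-1)!}\ad(\sd)^i(\s_a\s_{b,j}).
\end{multline*}
By the Leibniz rule, the coefficient of $\s_{a,l}\s_{b,m}$ in the inner sum is
\[
\frac{(-1)^l(a+n-1)!}{l!\,m!}\sum_{j=0}^m(-1)^{m-j}\binom mj\binom{K-2-n+j}{a+n-1}.
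\]
The sum over $j$ is an $m$-th finite difference, and it equals $\binom{K-2-n}{a+l-1}$. The inner sum is therefore $(K-2-n)!\,(a+n-1)!\,\mathsf{R}_{a,b,n}$. Now express the $L$-values through the $\omega_m$, and use $(-\ii)^b=(-\ii)^K\ii^a(-1)^n$. This shows that $I$ is \eqref{eq:quad} times a non-zero constant that depends only on $K$.

Integration against $\bar fy^{K-2}$ over a fundamental domain is a linear form on the functions for which it converges. Extend it linearly, in any way, to all functions of $\tau$. Applying it to the coefficients of $\Omega_K$ gives an element of both kernels with quadratic part $I$. Dividing by the constant gives $\mathsf{r}_f$.
\end{proof}

\subsection{The leading term}

For $F\in\mathfrak{L}$ of depth $r\geq1$, let $F^\flat\in\B$ be the class of $F(0,x_1,\dots,x_r)$. We first relate sparseness to inner derivations.

\begin{lemma}\label{lem:inner}
Let $F\in\mathfrak{L}$ have depth $r\geq1$.
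\begin{enumerate}
\item If $\partial_F=-\ad(Y)$ on $\B$ for some $Y\in\B$ of depth $r$, then $F$ is sparse and $F^\flat=Y$.
\item If $F$ is sparse and cyclically invariant, then $\partial_F=-\ad(F^\flat)$ on $\B$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:action}, the equality $\partial_F=-\ad(Y)$ says that, for all $j\geq1$,
\[
y_0^jF-y_r^jF\equiv y_0^j\,Y(y_1,\dots,y_r)-y_r^j\,Y(y_0,\dots,y_{r-1})
\]
modulo monomials that miss a variable. Take $j$ larger than the degrees of $F$ and $Y$, and compare the terms divisible by $y_0^j$. We find that the terms of $F$ divisible by $y_1\cdots y_r$ add up to $Y(y_1,\dots,y_r)$. This proves the first claim.

If $F$ is sparse, then $y_0^jF\equiv y_0^jF^\flat(y_1,\dots,y_r)$. Cyclic invariance gives $y_r^jF\equiv y_r^jF^\flat(y_0,\dots,y_{r-1})$ as well. This proves the second claim.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $F\in\ls$ have depth four. If $F$ is sparse and $F^\flat=0$, then $F=0$.
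\end{lemma}

\begin{proof}
No monomial of $F$ is divisible by $y_1y_2y_3y_4$. By cyclic invariance, every monomial involves at most three variables. Suppose that $F\neq0$, and choose a monomial of $F$ with the largest number $k$ of variables. Then $1\leq k\leq3$, since $e_1^4$ does not occur in a Lie polynomial. Let $j_1,\dots,j_k$ be its positive exponents, in cyclic order. Write $c(m_1,\dots,m_k)$ for the coefficient in $F$ of a monomial whose exponents are, cyclically, $j_1$ followed by $m_1$ zeros, then $j_2$ followed by $m_2$ zeros, and so on.

Take $\mathbf{m}=(m_1,\dots,m_k)$ with sum $4-k$. It describes a word of depth three. Let $\mathbf{1}_i$ be the $i$-th unit vector. The coefficient of $z^0$ in \eqref{eq:stuffle} inserts a zero exponent in each cyclic position, which gives
\[
\sum_i(m_i+1)\,c(\mathbf{m}+\mathbf{1}_i)=0.
\]
As a Lie polynomial, $F$ is also orthogonal to the shuffle product of this word with $e_1$. Inserting $e_1$ splits one exponent into two parts. By the maximality of $k$, only the splittings with a zero part contribute. There are two such splittings of each positive exponent, and one of each zero exponent. Hence
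\[
\sum_i(m_i+2)\,c(\mathbf{m}+\mathbf{1}_i)=0.
\]
It follows that $\sum_ic(\mathbf{m}+\mathbf{1}_i)=0$ and $\sum_im_i\,c(\mathbf{m}+\mathbf{1}_i)=0$.

For $k=1$, this gives $c(4)=0$. For $k=2$, the choices $\mathbf{m}=(2,0)$ and $(0,2)$ show that $c(3,0)$, $c(2,1)$, $c(1,2)$ and $c(0,3)$ vanish. For $k=3$, the choices $\mathbf{m}=\mathbf{1}_i$ show that $c(2\cdot\mathbf{1}_i)=0$, and that any two of $c(1,1,0)$, $c(1,0,1)$, $c(0,1,1)$ have sum zero. In each case $c$ vanishes identically, which contradicts the choice of the monomial.
\end{proof}

The next lemma recovers Brown's formula from the deformed grafting. Put $\beta_a=D_ab_2=(x_1-x_2)^a$.

\begin{lemma}\label{lem:M}
For $p\in P_K$, let
\[
M_p=\sum_{a+b=K-4}p_{a+2,b+2}\Big(a(a+1)\,D_a[b_2,\beta_b]+(a+1)(b+1)\,[\beta_a,\beta_b]\Big).
\]
Then $M_p=-(K-2)(K-3)\,\ee_p^\flat$.
\end{lemma}

\begin{proof}
Put $u=x_1-x_2$, $v=x_2-x_3$ and $w=x_3-x_4$. Dropping from $\ee_p$ the terms that miss one of $y_1,\dots,y_4$ leaves
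\begin{equation}\label{eq:eflat}
\ee_p^\flat=-p_1(u,w)-x_1\,p_0(v,-w)+x_4\,p_0(u,-v).
\end{equation}
We have $D_a[b_2,\beta_b]=[\beta_a,\beta_b]+[b_2,D_a\beta_b]$, and \eqref{eq:action} gives
\[
D_a\beta_b=u^{a-1}\big((u+v)^b-v^b\big)+v^{a-1}\big(u^b-(u+v)^b\big).
\]
This polynomial is zero in $\B$ if $a=1$ or $b=1$, and so is $\beta_1=x_1-x_2$. We may therefore sum over all odd $a,b\geq1$, so that $\sum p_{a+2,b+2}x^{a+1}y^{b+1}=p$.

As $a+b+1=K-3$ and $p$ is antisymmetric, the terms $[\beta_a,\beta_b]$ add up to
\[
(K-3)\sum p_{a+2,b+2}(a+1)[\beta_a,\beta_b]=(K-2)(K-3)\,p_1(u,w).
\]
The other terms add up to $x_1J(v,w)-x_4J(u,v)$, where $q=y^{-1}\partial_x^2p$ and
\[
J(u,v)=q(u,u+v)-q(v,u+v)-q(u,v)+q(v,u).
\]
Now use \eqref{eq:period}, and then Euler's identity for $p=p(u,v)$:
\begin{align*}
J(u,v)&=\frac{(\partial_u-\partial_v)^2p}{u+v}-\frac{\partial_u^2p}{v}-\frac{\partial_v^2p}{u}\\
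&=-\frac{(u^2\partial_u^2+2uv\,\partial_u\partial_v+v^2\partial_v^2)\,p}{uv(u+v)}=(K-2)(K-3)\,p_0(u,-v).
\end{align*}
Comparing with \eqref{eq:eflat} gives the statement.
\end{proof}

\begin{theorem}\label{thm:main}
Let $f$ be a normalised cuspidal Hecke eigenform of weight $K$, and let $p=p_f$. There is an element of weight $K$ in $\gm\otimes\mathbb{C}$,
\[
\xi_f=\sum_{a<b}p_{a,b}\{\sigma_a,\sigma_b\}+(\text{brackets of at least four }\sigma_k),
\]
which is sparse in every depth and satisfies
\[
\xi_f=-\mu_f\,\ee_p+(\text{depth}\geq5),\qquad\mu_f=\frac{\pi^2}{2}\,\frac{L(f,K-3)}{L(f,K-1)}\neq0 .
\]
Consequently, $\ee_p\in\dg$ for every $K$ and every $p\in P_K$, and $\ee_p$ has a lift to $\gm$ that is sparse in every depth.
\end{theorem}

\begin{proof}
Since $K\geq12$, the Euler product of $L(f,\cdot)$ converges absolutely at $K-3$ and $K-1$. So $\omega_{K-3}$ and $\omega_{K-1}$ are non-zero. Let $\mathsf{r}$ be the part of $\mathsf{r}_f/\omega_{K-1}$ of even degree in $\sd$. Both $\varphi_+$ and $\varphi_-$ annihilate $\mathsf{r}_f$, so $\varphi_+(\mathsf{r})=0$. Every term of $\mathsf{r}$ has a positive even number of letters $\s_a$, because $K$ is even and larger than two.

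Let $\xi_f$ be the image of $\mathsf{r}$ under $\sd\mapsto0$, $\s_a\mapsto\sigma_a$. By \eqref{eq:pf}, the terms with $n=0$ in \eqref{eq:quad} add up to $\omega_{K-1}\sum p_{a,b}\s_a\s_b$. So $\xi_f$ has the stated form. Its part of depth two vanishes by \eqref{eq:IT}. Its part of depth three then lies in $\ls\otimes\mathbb{C}$, and vanishes by parity. Its part $F$ of depth four therefore lies in $\ls\otimes\mathbb{C}$.

Inner derivations form an ideal, so $\varphi_+$ sends every bracket that contains $\sd$ to an inner derivation. Hence $\partial_{\xi_f}$ is inner on $\B\otimes\mathbb{C}$. By Lemma \ref{lem:inner}, each depth component of $\xi_f$ is sparse.

Consider the part of $\varphi_+(\mathsf{r})$ that raises the depth by exactly four. Each letter raises the depth by at least one. Apart from $\partial_F$, only the terms with two letters $\sd$ and two letters $\s_a$ contribute. By \eqref{eq:pf}, \eqref{eq:quad} and the antisymmetry of $p$, these terms are
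\[
-\frac{\omega_{K-3}}{8\,\omega_{K-1}}\sum_{a+b=K-4}p_{a+2,b+2}\Big(a(a+1)[\s_a,\s_{b,2}]-(a+1)(b+1)[\s_{a,1},\s_{b,1}]\Big).
\]
In lowest depth, the map $\varphi_+$ is given by
\[
\s_a\mapsto D_a,\qquad\s_{a,1}\mapsto-\ad(\beta_a),\qquad\s_{a,2}\mapsto-\ad([b_2,\beta_a]).
\]
We conclude that
\[
\partial_F+\frac{\omega_{K-3}}{8\,\omega_{K-1}}\ad(M_p)=0 .
\]
The definition of $\omega_m$ gives $\mu_f=(K-2)(K-3)\,\omega_{K-3}/(8\,\omega_{K-1})$. Lemmas \ref{lem:inner} and \ref{lem:M} now show that $F^\flat=-\mu_f\ee_p^\flat$. Applying Lemma \ref{lem:unique} to $F+\mu_f\ee_p$, we get $F=-\mu_f\ee_p$.

Finally, consider the elements of $\gm$ of weight $K$ and depth at least four that are sparse in every depth. Their parts of depth four form a rational vector space. Its complexification contains $\ee_{p_f}$ for all eigenforms $f$, and the $p_f$ span $P_K\otimes\mathbb{C}$. So this space contains $\ee_p$ for all $p\in P_K$.
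\end{proof}

\begin{example}
In weight $12$ we have $\omega_9/\omega_{11}=691/1620$ \cite{KZ}. There are no non-zero fourfold brackets in this weight. With $p=x^2y^2(x^2-y^2)^3$, for which $p_{3,9}=-1$ and $p_{5,7}=3$, the theorem gives
\[
\{\sigma_3,\sigma_9\}-3\{\sigma_5,\sigma_7\}=\frac{691}{144}\,\ee_p+(\text{depth}\geq5).
\]
This is the factor that Brown found by direct computation \cite{Br21}.
\end{example}

\subsection{Freeness}

The exceptional elements act by inner derivations of a free algebra. This lets us control their brackets in all depths. We will use Lazard elimination \cite{Reu}: if an alphabet is split as $\mathcal{Y}\sqcup\mathcal{Z}$, then the Lie ideal generated by $\mathcal{Z}$ is free on the elements $\ad(y_1)\cdots\ad(y_m)z$, with $y_i\in\mathcal{Y}$ and $z\in\mathcal{Z}$. These elements also freely generate an associative subalgebra.

Grade $\B$ by the number $\nu$ of letters $b_k$ with $k$ even. In polynomial notation, $\nu$ counts the odd exponents.

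\begin{lemma}\label{lem:nu}
The element $\ee_p^\flat$ has no terms with $\nu<2$. If $Y_p$ denotes its part with $\nu=2$, then $p\mapsto Y_p$ is injective on $\bigoplus_KP_K$.
\end{lemma}

\begin{proof}
We may fix $K$. The polynomial $p_1(u,w)$ is odd in $u$, so each monomial in \eqref{eq:eflat} has an odd exponent. The total degree $K-4$ is even, so $\nu\geq2$.

For $a,b\geq5$, the monomial $x_1^{a-3}x_2x_3x_4^{b-3}$ has $\nu=2$. Its coefficient in \eqref{eq:eflat} is $(a-2)(b-2)p_{a,b}$. If $Y_p=0$, it follows that $p=c\,(x^2y^{K-4}-x^{K-4}y^2)$. Differentiating the second equation of \eqref{eq:period} at $u=0$ gives $(\partial_yp)(1,1)=0$. So $c\,(K-6)=0$, and $p=0$.
\end{proof}

By \eqref{eq:graft}, we have $D_3b_k=[b_k,b_3]-2[b_{k+1},b_2]$ in $\B$. So $D_3$ does not decrease $\nu$. Let $D$ be the part of $D_3$ that preserves $\nu$. It is obtained by omitting the second bracket when $k$ is odd.

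\begin{lemma}\label{lem:D}
The derivation $D$ is injective on the Lie polynomials in $b_2,b_3,\dots$ that have $\nu=2$.
\end{lemma}

\begin{proof}
The derivation $D$ raises the number of letters $b_3$ by at most one. It suffices to prove the claim for the part $D'$ that raises it by exactly one. We have $D'b_k=\epsilon_k[b_k,b_3]$, where $\epsilon_2=3$ and $\epsilon_k=1$ for $k\geq3$.

By Lazard elimination, the Lie polynomials in question lie in the free associative algebra on the elements $b_k^{(i)}=(-\ad b_3)^ib_k$, with $k\neq3$. There we have $D'b_k^{(i)}=\epsilon_kb_k^{(i+1)}$. Fix $k_1,\dots,k_r$ with $r\geq1$, and identify $b_{k_1}^{(i_1)}\cdots b_{k_r}^{(i_r)}$ with $z_1^{i_1}\cdots z_r^{i_r}$. Then $D'$ is multiplication by $\epsilon_{k_1}z_1+\dots+\epsilon_{k_r}z_r$, which is injective.
\end{proof}

\begin{theorem}\label{thm:free}
Let $p$ run through a homogeneous basis of $\bigoplus_KP_K$. Then $\bar\sigma_3$ and the elements $\ee_p$ freely generate a Lie subalgebra of $\dg$.
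\end{theorem}

\begin{proof}
These elements lie in $\dg$ by Theorem \ref{thm:main}. By Lazard elimination and the depth grading, it suffices to show that the iterated Ihara brackets $\{\bar\sigma_3,\cdot\}^n\ee_p$, $n\geq0$, satisfy no Lie relation. By Lemma \ref{lem:inner}, they act on $\B$ as $-\ad(D_3^n\ee_p^\flat)$. The centre of $\B$ consists of the scalars. So it suffices to show that the elements
\[
D_3^n\ee_p^\flat=D^nY_p+(\text{terms with }\nu>2)
\]
freely generate an associative subalgebra of $\B$.

By Lemma \ref{lem:M} and \eqref{eq:graft}, the $D^nY_p$ are Lie polynomials in the letters $b_k$. They are linearly independent by Lemmas \ref{lem:nu} and \ref{lem:D}, since different $n$ give different depths. Now eliminate the letters $b_k$ with $k$ odd. The resulting free generators all have $\nu=1$. So the $D^nY_p$ are linearly independent elements of degree two in a free associative algebra, and therefore they satisfy no relation. The part of lowest $\nu$ in a relation among the $D_3^n\ee_p^\flat$ would be such a relation.
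\end{proof}

\begin{corollary}
The Hilbert series of the depth-graded motivic multiple zeta values modulo $\zeta^{\mathfrak m}(2)$ is coefficientwise at least
\[
\frac{1}{1-s^3t-\mathbb{S}t^4}.
\]
For every $r$, their dimension in weight $3r$ and depth $r$ is at least the value predicted by \eqref{eq:BK}.
\end{corollary}

\begin{proof}
The displayed series belongs to the enveloping algebra of the free Lie algebra in Theorem \ref{thm:free}, which embeds in the enveloping algebra of $\dg$. Every monomial $s^kt^r$ in its denominator, and in that of \eqref{eq:BK}, has $k\geq3r$. In both denominators, the terms with $k=3r$ are $1-s^3t-s^{12}t^4$. The two series therefore have the same coefficient of $s^{3r}t^r$.
\end{proof}

\end{document}
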